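\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Small eigenvalues without pinching]
{Small eigenvalues in negative curvature without pinching}
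\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Soit $M$ une vari\'et\'e ferm\'ee \`a courbure strictement n\'egative, de
dimension $n\geq 3$. Le nombre de ses petites valeurs propres est major\'e
par $C(n)\int_M|\scal|^{n/2}$. Aucun invariant topologique ne peut remplacer
cette int\'egrale, m\^eme en courbure au plus $-1$.

\bigskip

We show that a closed negatively curved manifold $M$ of dimension $n\geq 3$
has at most $C(n)\int_M|\scal|^{n/2}$ small eigenvalues, whatever the
pinching of its curvature. In contrast to the case of surfaces, no
topological invariant can take the place of this integral. In every
dimension $n\geq 3$ there are closed manifolds on which each finite sequence
$0<\mu_1<\dots<\mu_N$ is the beginning of the positive spectrum of a metric
of sectional curvature at most $-1$.
\end{abstract}

\maketitle

\section{Introduction}

An eigenvalue of the Laplacian on a negatively curved manifold $M$ is called
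\emph{small} if it does not exceed the bottom $\lambda_0(\tilde M)$ of the
spectrum of the universal covering. Write $\cN(M)$ for the number of small
eigenvalues, counted with multiplicity. For closed surfaces this number is
controlled by the topology. Buser proved the bound $4g-2$ for hyperbolic
surfaces of genus $g$, and he gave examples with $2g-2$ eigenvalues close to
zero \cite{Bu92}. Otal and Rosas \cite{OR09} found the optimal bound
\begin{equation}\label{surface}
\cN(S)\leq -\chi(S)=\frac{1}{4\pi}\int_S|\scal|
\end{equation}
for all analytic metrics of negative curvature, and Ballmann, Matthiesen and
Mondal \cite{BMM16} extended it to smooth metrics. No lower bound for the
curvature is involved.

In dimension $n\geq 3$, the estimates known to us all depend on such a
bound. Let $M$ be complete, of finite volume and of curvature in
$[-b^2,-1]$, so that $\lambda_0(\tilde M)\geq (n-1)^2/4$. Denote by
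$0=\lambda_0(M)<\lambda_1(M)\leq\dots$ the minimax values of its Laplacian.
Schoen's inequality $\lambda_1(M)\geq c(n,b)/\vol(M)^2$ is proved in
\cite{S82,DR86,D87}. Buser, Colbois and Dodziuk \cite{BCD93} showed that
there are at most $C(n,b)\vol(M)$ eigenvalues below $(n-1)^2/4$.
Hamenst\"adt \cite{H18} obtained estimates of both kinds by comparing $M$
with its thick part. Recently Ballmann and Polymerakis \cite{BP26}
generalized the theorem of \cite{BCD93}, with bounds in terms of the lower
curvature bound and the volume, or of the pinching and the simplicial volume.

We ask what remains of (\ref{surface}) when $b$ is not controlled. Its right
hand side can be read as a curvature integral or as a topological invariant.
Our first result is that, up to a constant, the first reading is correct in
all dimensions. Put
\[\cE(M)=\int_M|\scal|^{n/2}.\]

\begin{thm}\label{thm1}
For every $n\geq 3$ there is a number $C=C(n)$ with the following property.
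Let $M$ be a complete $n$-manifold of finite volume whose curvature lies in
$[-b^2,-1]$ for some $b$. Then
\begin{enumerate}
\item $\cN(M)\leq C\,\cE(M)$,
\item $\lambda_1(M)\geq e^{-C\cE(M)}\lambda_0(\tilde M)$.
\end{enumerate}
\end{thm}

Both inequalities are invariant under scaling, so they apply to every closed
manifold of negative curvature. As $\cE(M)\leq n^nb^n\vol(M)$, the first one
contains the bound $\cN(M)\leq C(n)b^n\vol(M)$. Cyclic coverings show that
its linear order is optimal. The second inequality does not imply Schoen's,
but its exponential order is optimal as well (Remark \ref{sharp}). The
constant $C$ is not explicit.

The proof uses a thick-thin decomposition whose Margulis constant varies from
point to point. It is a fixed multiple of the \emph{regularity radius}
$\varrho(x)$, which is roughly the radius of the largest almost Euclidean
ball about a lift of $x$ to $\tilde M$ (see Section \ref{radius}). The main
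step is

\begin{thm}\label{thm2}
If $M$ is a complete manifold of dimension $n\geq 3$, of finite volume and
of bounded nonpositive curvature, then
\[\int_M\varrho^{-n}\leq C(n)\,\cE(M).\]
\end{thm}

The second reading of (\ref{surface}) fails in every dimension $n\geq 3$.

\begin{thm}\label{thm3}
Let $M'$ be a closed hyperbolic $3$-manifold, or a closed arithmetic
hyperbolic manifold of simplest type of dimension $n\geq 4$. Then $M'$ has a
finite cover $M$ with the following property. For every $N$ and all numbers
$0<\mu_1<\mu_2<\dots<\mu_N$ there is a smooth metric on $M$ of sectional
curvature at most $-1$ with
\[\lambda_i(M)=\mu_i\qquad(1\leq i\leq N).\]
If $n\geq 7$, the same holds for all $0<\mu_1<\mu_2\leq\dots\leq\mu_N$.
\end{thm}

\begin{cor}
For every $n\geq 3$ there is a closed $n$-manifold which carries, for all
$N$ and $\epsilon>0$, a metric of curvature at most $-1$ with
$\lambda_N<\epsilon$. If $n\geq 7$, then the multiplicity of small
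eigenvalues is unbounded among these metrics.
\end{cor}

Theorem \ref{thm3} is a version in negative curvature of a theorem of Colin
de Verdi\`ere \cite{CdV87}, who prescribed a finite part of the spectrum on
any closed manifold of dimension at least three. Lohkamp \cite{L96} achieved
this with negative Ricci curvature. Results under conditions on the sectional
curvature, such as the large multiplicities in \cite{FH05} and the
approximate prescription in \cite{Mu26}, allow the manifold to vary. We do
not know whether multiplicities can be prescribed for $n\leq 6$, or whether
the multiplicity of $\lambda_1$ can be prescribed.

Theorem \ref{thm2} is proved in Section \ref{radius} and Theorem \ref{thm1}
in Section \ref{count}. The last two sections do not depend on these. In
Section \ref{collapse} we collapse a tube about a totally geodesic
submanifold to a ball, keeping the curvature negative, so that the volume of
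the fibres is approximately proportional to any given function. Theorem
\ref{thm3} is deduced in Section \ref{prescribe}.

\section{Bounding the regularity radius from below}\label{radius}

In this section we prove Theorem \ref{thm2}. Let $X$ be a Hadamard manifold
of dimension $n\geq 3$ with bounded curvature. The bound will not enter any
estimate: here and in Section \ref{count}, $c$ and $C$ denote positive
numbers which depend only on $n$. Since the curvature has a sign, we have
$|\Rm|\leq C|\scal|$.

For a Lipschitz map $u$ from a Euclidean ball to $\R^n$, Theorem 3.1 of
\cite{FJM02} provides a rotation $A$ with
$\int|du-A|^2\leq C\int\dist(du,SO(n))^2$. Suppose that $du$ is uniformly
close to $SO(n)$, and apply this to the ball of radius $|z-y|$ about $y$.
The Poincar\'e inequality and the Lipschitz bound give
$|u(z)-u(y)-A(z-y)|\leq\frac12|z-y|$. Hence we can fix
$\delta_0=\delta_0(n)\in(0,\frac1{100})$ so that the following holds.
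\begin{itemize}
\item[($*$)] A Lipschitz map from an open subset of $\R^n$ to $\R^n$ whose
differential is almost everywhere orientation preserving and
$(1+\delta_0)$-bilipschitz is locally bilipschitz.
\end{itemize}

A \emph{chart} for an open ball $B(x,r)\subset X$ is a smooth
$(1+\delta_0)$-bilipschitz embedding into $\R^n$ which maps $x$ to $0$, and
each of whose components is a difference of two smooth convex $2$-Lipschitz
functions. Coordinates of this kind are familiar from spaces with curvature
bounded above \cite{LN19}. The \emph{regularity radius} $\varrho(x)$ is the
supremum of all $r$ such that $B(x,r)$ has a chart. Up to a translation,
charts restrict to charts of smaller balls. So either $\varrho\equiv\infty$,
and there is nothing to prove, or $\varrho$ is finite and $1$-Lipschitz.

As in Anderson's treatment of the harmonic radius \cite{An90}, we study
$\varrho$ by passing to limits. All limits in this section are taken along a
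fixed nonprincipal ultrafilter. A sequence $(X_j,x_j)$ of pointed Hadamard
manifolds has an ultralimit $(Y,x)$, which is a complete ${\rm CAT}(0)$
space. We write $\varrho_\infty:Y\to[0,\infty]$ for the limit of the
regularity radii.

\begin{lemma}\label{euclid}
If a ball $B(y,R)\subset Y$ is isometric to a Euclidean ball of radius $R$
with center $y$, then $\varrho_\infty(y)\geq R$.
\end{lemma}
\begin{proof}
Let $y=(y_j)$ and $r<R$. Represent the points $\pm\frac r2e_i$ of the ball by
sequences $p_{ij}^\pm\in X_j$. Define $F_j:B(y_j,r)\to\R^n$ by its components
\[F_j^i=\frac1{2r}\bigl(\dist(p^-_{ij},\cdot)^2-\dist(p^+_{ij},\cdot)^2\bigr).\]
For almost all $j$ these are differences of convex $2$-Lipschitz functions,
and $F_j$ converges to the identity map of the Euclidean ball.

Let $\gamma_j$ be any sequence of unit speed geodesic segments in
$B(y_j,r)$. Prolonged by $(R-r)/2$ at both ends, they converge to a Euclidean
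segment, with direction $v$ say. If convex functions on an interval converge
uniformly to a smooth function, then their derivatives converge locally
uniformly. Thus $(F_j\circ\gamma_j)'\to v$ uniformly on the original
segments. As the segments were arbitrary, $F_j$ is
$(1+\delta_0)$-bilipschitz for almost all $j$.
\end{proof}

In particular $\inf_X\varrho>0$. Otherwise we could choose base points and
rescale $X$ so that both the curvature bound and the regularity radius at the
base points tend to zero. The limit would be $\R^n$, which contradicts the
lemma.

\begin{lemma}\label{flat}
Let $y=(y_j)\in Y$ and $0<r<\varrho_\infty(y)$. If
$\int_{B(y_j,r)}|\scal|^{n/2}\to0$, then a neighborhood of $y$ is isometric
to an open subset of $\R^n$. In charts for the balls $B(y_j,r)$, the metric
tensors converge near $0$ in $L^p$, for all $p<\infty$, to the tensor of this
flat metric.
\end{lemma}
\begin{proof}
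The images of the charts contain the Euclidean ball $O$ of radius $r/2$. View
the metrics $g_j$ as metrics on $O$. Their distance functions $\dist_j$
converge uniformly to that of a neighborhood of $y$. By H\"older's
inequality, $\int_O|\Rm_j|\to0$.

The norm of the Hessian of a convex function is at most its Laplacian. So
integration by parts against a cut-off function bounds the Hessians of the
coordinate functions in $L^1(O)$. This means that the Christoffel symbols of
$g_j$ are bounded in $L^1(O)$.

For $p\in O$, consider a positive orthonormal coframe which is parallel along
the Euclidean rays from $p$. The usual formula for the connection in a radial
gauge bounds its covariant derivative at $q$ by
$Cr\int_0^1|\Rm_j|((1-t)p+tq)\,dt$. For each $t$, one of the numbers $t,1-t$
is at least $\frac12$. Hence the integral of this bound over $p$ and $q$ is
at most $Cr^{n+1}\int_O|\Rm_j|$. For suitable $p$ we thus obtain coframes
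$e_j$ with $\nabla e_j\to0$ in $L^1(O)$.

The coefficients of $e_j$ are bounded in $W^{1,1}\cap L^\infty$. So $e_j$
converges in every $L^p$, $p<\infty$, to a coframe $e$ with $de=0$. Write
$e=du$ with $u:O\to\R^n$. Then $g_j$ converges to the pull-back of the
Euclidean metric by $u$. By ($*$) and invariance of domain, $u$ is a
bilipschitz homeomorphism from a neighborhood of $0$ onto a Euclidean ball.
We use $u$ as a coordinate there, and it remains to show that
$\dist(p,q)=|p-q|$ in this coordinate.

The gradient of $\dist_j(p,\cdot)$ has norm one. Passing to the weak limit we
get $\dist(p,q)\leq|p-q|$. For the converse, let
$f_j=\frac12\dist_j(p,\cdot)^2$ and $f=\lim f_j$. Let $v\in\R^n$ be a unit
vector and let $E_j$ be the vector field with $e_j(E_j)=v$. Then
$\nabla E_j\to0$ in $L^1$, and $\Hess f_j\geq g_j$ by comparison. For every
test function $\phi\geq0$ we have
\[\int\phi\leq\int\phi\,\Hess f_j(E_j,E_j)=-\int(E_j\phi)(E_jf_j)+o(1),\]
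where the integrals refer to $g_j$. In the limit,
$\int\phi\,du\leq-\int\partial_v\phi\,\partial_vf\,du$. By approximation this
holds for all Lipschitz functions $\phi\geq0$ of compact support. So
$f(q)-\frac12|q-p|^2$ is a convex function of $q$. It vanishes to second
order at $p$, hence it is nonnegative.
\end{proof}

Let $\hat d$ and $\hat v$ be the distance and the volume of the conformal
metric $\varrho^{-2}g$ on $X$, and write $\hat B$ for its balls. The function
$\log\varrho$ is $1$-Lipschitz for $\hat d$. Moreover, $\hat d$ is a length
metric whose balls of radius $\frac1{10}$ are uniformly bilipschitz to
Euclidean domains. Hence the covering numbers and the $\hat v$-volume of
$\hat B(x,R)$ are bounded in terms of $n$ and $R$, and
$\hat v(\hat B(x,1))\geq c$. Put
\[\phi_x(y)=\frac{(5-\hat d(x,y))_+}{\int_X(5-\hat d(x',y))_+\,d\hat v(x')}.\]
The function $\phi_x$ is $C$-Lipschitz for $\hat d$. It vanishes outside
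$\hat B(x,5)$ and is at least $c$ on $\hat B(x,4)$, and
\begin{equation}\label{partition}
\int_X\phi_x(y)\,d\hat v(x)=1\quad\text{for all }y.
\end{equation}
Define
\[I(x)=-\int_X\langle\nabla\varrho^{2-n},\nabla\phi_x\rangle.\]
This number is invariant under scaling, and $|I(x)|\leq C$. The next lemma
says that $\varrho^{2-n}$ is strictly subharmonic on average wherever there
is little curvature.

\begin{lemma}\label{subharmonic}
There is a number $\epsilon=\epsilon(n)>0$ such that for all $x\in X$,
\[I(x)\geq\epsilon\quad\text{or}\quad
\int_{\hat B(x,1/\epsilon)}|\scal|^{n/2}\geq\epsilon.\]
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $(X_j,x_j)$ for $\epsilon=1/j$. Scale them
so that $\varrho(x_j)=1$. Let $Z$ be the component of $x$ in the set
$\{\varrho_\infty>0\}\subset Y$. By Lemma \ref{flat}, $Z$ is a flat manifold.
Every ball $B(y,R)$ contained in $Z$ is a Euclidean ball. Indeed, $Y$ is
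complete and ${\rm CAT}(0)$, so the exponential map at $y$ is a bijective
local isometry from the Euclidean ball of radius $R$ onto the convex set
$B(y,R)$.

\emph{Step 1: The function $\varrho_\infty^{2-n}$ is subharmonic on $Z$.}
Let $y\in Z$. The ball $B(y,\varrho_\infty(y))$ lies in $Z$, so it is
Euclidean and has compact closure. If $\varrho_\infty$ were positive on this
closure, then a larger ball about $y$ would lie in $Z$, contradicting Lemma
\ref{euclid}. Thus there is a point $z_y$ with
\[\varrho_\infty(z_y)=0,\qquad\dist(y,z_y)=\varrho_\infty(y).\]
We have $\varrho_\infty^{2-n}\geq\dist(\cdot,z_y)^{2-n}$, with equality at
$y$, and the right hand side is harmonic near $y$. This proves the claim.
Also, $\varrho_\infty$ decreases with unit speed from $y$ to $z_y$, so
$|\nabla\varrho_\infty|=1$ almost everywhere.

\emph{Step 2: It is harmonic near $x$.}
Let $\phi=\lim\phi_{x_j}$. The balls $\hat B(x_j,5)$ converge to a compact
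subset of $Z$, which we cover by finitely many of the neighborhoods from
Lemma \ref{flat}. In the charts, the metric tensors converge strongly, and
the differentials of $\phi_{x_j}$ and of the regularity radii converge
weakly. The latter have norm at most one and their limit has norm one, so
they converge strongly in $L^2$. With uniformly Lipschitz partitions of unity
we obtain
\[0\geq\lim I(x_j)=-\int_Z\langle\nabla\varrho_\infty^{2-n},\nabla\phi\rangle.\]
By Step 1, the right hand side is the integral of $\phi$ against a
nonnegative measure, the Laplacian of $\varrho_\infty^{2-n}$. Hence
$\varrho_\infty^{2-n}$ is harmonic on the component $U$ of $x$ in
$\{\phi>0\}$.

For $y\in U$, the maximum principle now gives
$\varrho_\infty=\dist(\cdot,z_y)$ near $y$. So $z_y$ is the boundary point of
the Euclidean ball $B(y,\varrho_\infty(y))$ in the direction
$-\nabla\varrho_\infty(y)$. In particular it is unique, and therefore locally
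constant in $y$. Thus there is a single point $z$ with $\varrho_\infty(z)=0$
and $\varrho_\infty=\dist(\cdot,z)$ on $U$.

\emph{Step 3: The unit ball about $z$ is Euclidean.}
Let $S$ be the component of $x$ in $U\cap\{\varrho_\infty=1\}$. Locally, $S$
is a round unit sphere in $\R^n$. Every path in $\{\varrho_\infty=1\}$ of
length less than $4$ which starts at $x$ lies in $U$. So the geodesics of $S$
issuing from $x$ are defined for all times less than $4$. Since
$\dim S\geq2$, they do not minimize beyond time $\pi$. It follows that $S$ is
compact, and there is a Riemannian covering $p:S^{n-1}\to S$.

The set $S$ is open in the sphere $\Sigma=\{\dist(\cdot,z)=1\}$, and we claim
that $S=\Sigma$. If not, $\dist(S,\Sigma-S)>\eta$ for some $\eta>0$. Choose a
finite $\frac\eta2$-dense subset $P$ of $S$. The set $\Sigma$ is the limit of
connected spheres in $X_j$. The intermediate value theorem on these spheres
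produces a point of $\Sigma$ at distance exactly $\eta$ from $P$. This point
lies neither in $S$ nor in $\Sigma-S$, which is absurd.

For $\xi\in S^{n-1}$ and $t\in[0,1]$, let $\Phi(t\xi)$ be the point at
distance $t$ from $z$ on the geodesic from $z$ to $p(\xi)$. For nearby
$\xi,\xi'$ we have $\dist(p(\xi),p(\xi'))=|\xi-\xi'|$. So $\Phi$ is
$1$-Lipschitz by the ${\rm CAT}(0)$ inequality. As geodesics in $Y$ can be
prolonged, $\Phi$ maps the closed Euclidean unit ball onto the closed unit
ball about $z$. The limit of the inverse exponential maps of the $X_j$ is a
$1$-Lipschitz surjection in the opposite direction. A $1$-Lipschitz
surjection of a compact metric space onto itself is an isometry. Hence $\Phi$
is an isometry, and Lemma \ref{euclid} gives $\varrho_\infty(z)\geq1$. This
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $M=X/\Gamma$. Since $\inf\varrho>0$, we have $\hat v(M)<\infty$. Let
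$e(x)$ be the curvature integral in Lemma \ref{subharmonic}. As $|I|\leq C$,
the lemma shows that $\epsilon\leq I+Ce$ on $M$.

An integral over $(X\times X)/\Gamma$ can be computed by integrating either
variable over $X$ and the other one over $M$. Together with
(\ref{partition}), this gives $\int_MI\,d\hat v=0$. In the same way,
\[\int_Me\,d\hat v=\int_M|\scal(y)|^{n/2}\,\hat v(\hat B(y,1/\epsilon))\,dy
\leq C\cE(M).\]
Therefore $\epsilon\,\hat v(M)\leq C\cE(M)$.
\end{proof}

\section{Counting small eigenvalues}\label{count}

We now prove Theorem \ref{thm1}. Let $M=X/\Gamma$ be as in that theorem. Write
$\lambda=\lambda_0(X)$ and
\[Q(f)=\int_M\bigl(|\nabla f|^2-\lambda f^2\bigr).\]
A test function in a chart shows that $\lambda\leq C\varrho^{-2}$ everywhere.
In particular, $\varrho$ is finite. Put $\tau=\inj/\varrho$, and recall that
the injectivity radius of $M$ is $1$-Lipschitz. Call an open subset of $M$
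\emph{elementary} if each component of its preimage in $X$ has a virtually
nilpotent stabilizer.

\begin{lemma}\label{margulis}
There is a number $\mu=\mu(n)\in(0,\frac1{100})$ such that
$\Omega=\{\tau<4\mu\}$ is elementary.
\end{lemma}
\begin{proof}
We use the Margulis lemma of Breuillard, Green and Tao (Corollary 11.17 of
\cite{BGT12}). It concerns a group acting discretely by isometries on a metric
space in which each ball of radius $4$ is covered by $K$ balls of radius $1$.
It states that the elements which move a given point by less than some
$\epsilon(K)>0$ generate a virtually nilpotent group.

Apply this to an orbit $\Gamma x\subset X$, with the distance multiplied by
$5/\varrho(x)$. Its balls of radius $4$ lie in charts, so $K$ depends only on
$n$. Thus for suitable $\mu$, the elements which move $x$ by less than
$8\mu\varrho(x)$ generate a virtually nilpotent group $\Gamma_x$. If $x$ lies
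over $\Omega$, then $\Gamma_x$ is nontrivial. Its nontrivial elements all have
the same fixed point set in $\partial X$, and the stabilizer of this set in
$\Gamma$ is virtually nilpotent (see \cite{Bo95}). The fixed point set is a
locally constant equivariant function of $x$, and the lemma follows.
\end{proof}

The bottom of the spectrum of a possibly incomplete manifold does not change
under amenable coverings \cite{BMP18}. Hence
\begin{equation}\label{amenable}
Q(f)\geq0\quad\text{if the support of $f\in H^1(M)$ lies in an elementary set.}
\end{equation}
Since $Q(1)<0$, we have $\Omega\neq M$. So the \emph{thick part}
$M_{\rm thick}=\{\tau\geq\mu\}$ has interior points.

Choose a maximal family of disjoint balls $B(x_i,r_i)$ with
$x_i\in M_{\rm thick}$ and $r_i=\mu\varrho(x_i)/100$. The balls
$B(x_i,100r_i)$ are embedded and have charts. Each $B(x_i,r_i)$ contributes at
least $c$ to $\int_M\varrho^{-n}$. By Theorem \ref{thm2}, the number $m$ of
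these balls satisfies
\begin{equation}\label{number}
1\leq m\leq C\cE(M).
\end{equation}
Let $B_i$ be the preimage of the Euclidean ball of radius $5r_i$ under the
chart at $x_i$. Then $B(x_i,4r_i)\subset B_i\subset B(x_i,6r_i)$. Maximality
and the Lipschitz bounds for $\varrho$ and $\inj$ imply the following.
\begin{itemize}
\item[(a)] The balls $B(x_i,3r_i)$ cover $M_{\rm thick}$.
\item[(b)] If $B_i$ meets $B_j$, then $r_j\leq2r_i$. No point lies in more
than $C$ of the sets $B_i$.
\item[(c)] If $B_i$ meets $\{\tau\leq2\mu\}$, then $B(x_i,12r_i)\subset\Omega$.
\end{itemize}
In view of (\ref{number}), the next two propositions prove Theorem \ref{thm1}.

\begin{proposition}
$\cN(M)\leq Cm$.
\end{proposition}
\begin{proof}
Let $\alpha=\frac\pi2\min\{1,(\tau/\mu-1)_+\}$ and
$A=\{\mu\leq\tau\leq2\mu\}$. Then $|\nabla\alpha|\leq C/\varrho$, and
$\nabla\alpha$ vanishes outside $A$. For $f\in H^1(M)$ put $f_0=f\cos\alpha$
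and $f_1=f\sin\alpha$. We have $f^2=f_0^2+f_1^2$ and
\begin{equation}\label{localize}
Q(f)=Q(f_0)+Q(f_1)-\int_M|\nabla\alpha|^2f^2.
\end{equation}

Let $\Lambda>0$. By comparison with the Neumann problem on a Euclidean ball,
there is a number $p=p(n,\Lambda)$ such that
\begin{equation}\label{neumann}
\int_{B_i}|\nabla h|^2\geq\Lambda\int_{B_i}\varrho^{-2}h^2
\end{equation}
for all $h$ in a subspace $H_i\subset H^1(B_i)$ of codimension $p$. The
function $f_1$ is supported in $M_{\rm thick}$. If $f_1|_{B_i}\in H_i$ for all
$i$, then (a), (b) and the bound $\lambda\leq C\varrho^{-2}$ yield
\[Q(f_1)\geq(c\Lambda-C)\int_M\varrho^{-2}f_1^2.\]

By (\ref{amenable}) there is a positive function $\psi$ on $\Omega$ with
$\Delta\psi+\lambda\psi=0$ (Theorem 2.1 of \cite{Su87}). For $h$ of compact
support in $\Omega$, integration by parts gives
$Q(h)=\int\psi^2|\nabla(h/\psi)|^2$. So by approximation,
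$Q(f_0)\geq\int\psi^2|\nabla(f_0/\psi)|^2$. In the charts, the equation for
$\psi$ is uniformly elliptic and of divergence form. By (c) and Moser's
Harnack inequality, $\sup_{B_i}\psi\leq C\inf_{B_i}\psi$ whenever $B_i$ meets
$A$. If $(f_0/\psi)|_{B_i}\in H_i$ for these $i$, then (\ref{neumann}) yields
\[Q(f_0)\geq c\Lambda\int_A\varrho^{-2}f_0^2.\]

Choose $\Lambda$ large in terms of $n$. By (\ref{localize}), we then have
\[Q(f)\geq\int_{M_{\rm thick}}\varrho^{-2}f^2\]
on a subspace of $H^1(M)$ of codimension at most $2pm$. Let $f$ be a finite
sum of eigenfunctions for small eigenvalues which lies in this subspace. Then
$Q(f)\leq0$, so $f$ vanishes on an open set. Applying polynomials in $\Delta$,
we see that its components in the eigenspaces vanish there too. By unique
continuation, $f=0$. Hence $\cN(M)\leq2pm$.
\end{proof}

\begin{proposition}
$\lambda_1(M)\geq e^{-Cm}\lambda$.
\end{proposition}
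\begin{proof}
The set $U=\bigcup B_i$ need not be connected, so we first single out one of
its components. Consider the bipartite graph whose vertices are the components
of the preimages of $U$ and of $\Omega$ in $X$, with an edge for each pair
which intersects. As $X$ is simply connected, this graph is a tree. The group
$\Gamma$ acts on it with virtually nilpotent edge stabilizers. Since $M$ has
finite volume, pinched negative curvature and dimension at least three, every
such action has a fixed point \cite{Be02}. So $\Gamma$ fixes a vertex, which
must lie over a component $U_0$ of $U$. The stabilizer of a branch of the tree
at this vertex fixes an edge. Therefore $\Omega\cup(U-U_0)$ is elementary.

Let $f\in H^1(M)$, and let $a_i$ be its mean value on $B_i$. If $B_i$ meets
$B_j$, then the Poincar\'e inequality in the chart at $x_i$ gives
$|a_i-a_j|^2\leq Cr_i^{2-n}\int_M|\nabla f|^2$. Any two of the sets
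$B_i\subset U_0$ are joined by a chain of at most $m$ such sets. By (b), the
radii along the chain vary by a factor of at most $2^m$. So if $a$ is one of
the numbers $a_i$ with $B_i\subset U_0$, then
\[\int_{U_0}\varrho^{-2}(f-a)^2\leq e^{Cm}\int_M|\nabla f|^2.\]

Let $\chi$ be the minimum of $1$ and the functions
$(\dist(\cdot,x_i)/r_i-3)_+$ for $B_i\subset U_0$. Then $\chi=1$ outside
$U_0$, and $|\nabla\chi|\leq C/\varrho$. By (a), the support of $\chi$ lies
in $\Omega\cup(U-U_0)$. Using (\ref{amenable}) we get
\begin{align*}
\lambda\int_M(f-a)^2&\leq\lambda\int_{U_0}(f-a)^2+\int_M|\nabla(\chi(f-a))|^2\\
&\leq2\int_M|\nabla f|^2+C\int_{U_0}\varrho^{-2}(f-a)^2
\leq e^{Cm}\int_M|\nabla f|^2.\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{sharp}
Let $M$ be a closed hyperbolic manifold which is separated by a totally
geodesic hypersurface $F$ with a wide collar $dt^2+\cosh^2(t)g_F$. Replace
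$\cosh t$ by an even strictly convex function which equals
$\frac12(\delta^2\cosh^2t+\sinh^2t)^{1/2}$ for $|t|\leq1$ and $\cosh t$ for
$|t|\geq6$. This can be done so that it converges smoothly on $|t|\geq1$ as
$\delta\to0$, and so that the curvature stays below a negative constant. Near
$F$ the curvature is $O((\delta^2+t^2)^{-1})$, hence
$\cE(M)=O(\log\frac1\delta)$. A test function which is locally constant
outside $\{|t|\leq\delta\}$ shows that $\lambda_1(M)=O(\delta^{n-2})$. So
$\lambda_1(M)/\lambda_0(\tilde M)$ can be exponentially small in $\cE(M)$.
\end{remark}

\section{Collapsing with prescribed fibre volume}\label{collapse}

Let $g_\HH$ be the metric of hyperbolic $k$-space $\HH^k$, where $\HH^1=\R$.
From now on $r$ is the distance from a base point in $\HH^k$, and
$B_R=\{r\leq R\}$. Let $F$ be a closed connected manifold of dimension
$d\geq k+1$. By a \emph{family} over $B_R$ we mean a smooth family $g=(g_x)$,
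$x\in B_R$, of negatively curved metrics on $F$. We begin with a criterion for
the metric $g_\HH+\delta^2g_x$ on $B_R\times F$ to be negatively curved.

A dot denotes the derivative along a unit speed geodesic in $B_R$. Put
$A=\frac12g^{-1}\dot g$. For tangent vectors $U,V,W$ of $F$ define
\begin{align*}
J(U)&=\tfrac12\ddot g(U,U)-|AU|^2=g((\dot A+A^2)U,U),\\
\cC(V,W;U)&=\tfrac12\bigl((\nabla_V\dot g)(W,U)-(\nabla_W\dot g)(V,U)\bigr),\\
\cK(V,W)&=-g(R(V,W)W,V).
\end{align*}
Norms, covariant derivatives and curvature refer to $g_x$. Call the family
\emph{admissible} if for each unit tangent vector of $B_R$ there is a number
$\kappa\geq0$ such that for all $U,V,W$,
\begin{equation}\label{admissible}
\cC(V,W;U)^2\leq\kappa\,\cK(V,W)|U|^2\quad\text{and}\quad
J(U)\geq(\kappa+\tfrac12)|U|^2.
\end{equation}
The second part of the next lemma is in the spirit of the interpolation of
metrics in a warped product used by Farrell and Jones \cite{FJ89}.

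\begin{lemma}\label{adiabatic}
Let $g$ be a family over $B_R$.
\begin{enumerate}
\item If $g$ is admissible, then $g_\HH+\delta^2g_x$ has curvature at most
$-\frac14$ for all small $\delta>0$.
\item Let $0<a<a'\leq R$, and let $g$ be admissible over $B_{a'}$. There is a
smooth convex function $\theta$, with $\theta=0$ on $[0,a]$ and $\theta'>0$
on $(a,\infty)$, such that $e^{2\Lambda\theta(r)}g$ is admissible over $B_R$
for all large $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the orthonormal frames which consist of an orthonormal frame for
$g_\HH$ and $\delta^{-1}$ times an orthonormal frame for $g_x$. The shape
operators of the fibres are the operators $A$. By the equations of Gauss and
Codazzi, the components of the curvature tensor with four vertical entries are
$\delta^{-2}$ times those of $g_x$, up to terms independent of $\delta$. Those
with three vertical entries are the components of $\pm\delta^{-1}\cC$. Those
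with two vertical entries or none are independent of $\delta$. Those with one
vertical entry vanish, since the horizontal slices are totally geodesic.

Let $\sigma$ be a decomposable unit bivector, with vertical part $\sigma_v$
and mixed part $\sigma_m$. Then $\sigma_v$ is decomposable, and the curvature
of $\sigma$ equals
\[-\delta^{-2}\cK(\sigma_v)\pm2\delta^{-1}\cC(\sigma_v;\sigma_m)+P(\sigma)\]
for a quadratic form $P$ independent of $\delta$. If $X\perp Y$ are horizontal
with $|X|=1$ and $U$ is vertical, then the Riccati equation gives
$P(X\wedge(Y+U))=-|Y|^2-J(U)$, with $J$ taken in the direction $X$.

Suppose that there are planes of curvature greater than $-\frac14$ for a
sequence $\delta\to0$. As the fibres are negatively curved,
$|\sigma_v|=O(\delta)$. After passing to a subsequence,
$\sigma_v/\delta\to V\wedge W$, and $\sigma$ converges to a plane which
contains a horizontal unit vector. Write this plane as $X\wedge(Y+U)$ with
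$|Y|^2+|U|^2=1$. Then
\[-\tfrac14\leq-\cK(V,W)+2\sqrt{\kappa\,\cK(V,W)}\,|U|-|Y|^2-J(U)\leq-\tfrac12.\]
This contradiction proves (1).

For (2), multiply $g$ by $e^{2\varphi}$, where $\varphi=\Lambda\theta(r)$. The
first inequality in (\ref{admissible}) is not affected, while $\dot A+A^2$
changes by $\ddot\varphi+2\dot\varphi A+\dot\varphi^2$. Let $\|A\|\leq C_0$,
and for $r>a$ put $\theta'(r)=\exp((1+2C_0^2)r-\frac1{r-a})$. Since
$\theta''\geq(1+2C_0^2)\theta'$ and $\ddot r\geq1-\dot r^2$, we get
\[\ddot\varphi+2\dot\varphi A\geq
\Lambda\theta'\bigl(1+2C_0^2\dot r^2-2C_0|\dot r|\bigr)\geq\tfrac12\Lambda\theta'.\]
So the family stays admissible over $B_{a'}$. Over $B_R-B_{a'}$, the first
inequality holds with a uniform $\kappa$ by compactness, and the second one
holds for large $\Lambda$.
\end{proof}

In an admissible family, the length of each curve in $F$ is a convex function
on the base. The volume of $F$ behaves like a product of lengths, and the next
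lemma shows that such a product is subject to no constraint.

\begin{lemma}\label{factor}
Every smooth positive function $V$ on $B_R\subset\HH^k$ is a product of $k+1$
smooth positive functions $a_0,\dots,a_k$ with $\Hess a_i\geq a_ig_\HH$.
\end{lemma}
\begin{proof}
In the Klein model, $B_R$ is a Euclidean ball. Along a geodesic, an affine
Euclidean parameter $s$ is a quotient $l/\cosh r$ of two solutions of the
equation $\ddot y=y$. So $\dot s\cosh^2r$ is constant, and a function
$a=h\cosh r$ satisfies $\ddot a=a+\dot s^2\cosh(r)\,\partial_s^2h$. Hence it
suffices to write $V_1=V/\cosh^{k+1}r$ as a product of $k+1$ positive
functions which are convex in the Euclidean sense.

Choose linear forms $l_0,\dots,l_k$ on $\R^k$ with $\sum l_i=0$ and
$\sum l_i(x)^2=|x|^2$. Put
\[\varphi_i=\frac{\log V_1}{k+1}+C_1\bigl(|x|^2-(k+1)l_i^2\bigr)+C_2l_i.\]
Then $\prod e^{\varphi_i}=V_1$. For large $C_1$, every unit vector $v$
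satisfies
\[D^2\varphi_i(v,v)\geq1-2C_1(k+1)l_i(v)^2.\]
If the right hand side is negative, then $|l_i(v)|$ is bounded away from zero,
and $d\varphi_i(v)^2\to\infty$ uniformly as $C_2\to\infty$. So for large $C_2$
we have $D^2\varphi_i+d\varphi_i^2\geq0$, which means that $e^{\varphi_i}$ is
convex.
\end{proof}

Now let $g_F$ be a hyperbolic metric on $F$. By $k+1$ \emph{walls} in $F$ we
mean closed embedded two-sided totally geodesic hypersurfaces
$\Sigma_0,\dots,\Sigma_k$ which have a common point, and any two of which are
orthogonal wherever they meet. They need not be connected.

Near $\Sigma_i$, let $y_i$ be the hyperbolic sine of the signed distance from
$\Sigma_i$. Fix a smooth even function $\psi$ with support in $[-1,1]$ which
is nonincreasing on $[0,1]$, with $\psi(0)=1$. For small $\epsilon>0$ define
one-forms $\omega_i=\psi(y_i/\epsilon)dy_i$ on $F$. For $w>0$ and $a_i\geq0$
put
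\[g(w,a)=w^2g_F+\sum_{i=0}^ka_i^2\omega_i^2.\]
This is a smooth version of grafting along all walls at once. We compute its
curvature by viewing it as a convex hypersurface in Minkowski space, as Mess
\cite{Me07} did for grafted surfaces.

\begin{lemma}\label{graft}
\begin{enumerate}
\item If $\epsilon$ is small, then $g(w,a)$ is negatively curved for all $w$
and $a$.
\item Let $a_0,\dots,a_k$ be smooth positive functions on $B_R$ with
$\Hess a_i\geq a_ig_\HH$, and let $w=\epsilon^{3/2}\cosh r$. For small
$\epsilon$ the family $g(w,a)$ is admissible, and there is a number
$c_\epsilon>0$ such that uniformly on $B_R$,
\[\vol(F,g(w,a))=c_\epsilon(1+O(\epsilon^{1/2}))\,a_0\cdots a_k\cosh^{d-k-1}r.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q\in F$. If $\epsilon$ is small, then the walls $\Sigma_i$ with
$q\in{\rm supp}\,\omega_i$ have a common point near $q$. As they are
orthogonal, the corresponding functions $y_i$ are part of a system of
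coordinates $y=(y_j)$ from the hyperboloid model. So near $q$ we have
\[g_F=\sum dy_j^2-d\zeta^2,\qquad\zeta=(1+|y|^2)^{1/2}.\]
We may assume that the other coordinates vanish at $q$, and hence
$|y(q)|=O(\epsilon)$. Put $E_j=(w^2+a_j^2\psi(y_j/\epsilon)^2)^{1/2}$ for the
coordinates which belong to these walls, and $E_j=w$ for the others. Then
\[g=g(w,a)=\bar g-w^2d\zeta^2,\qquad\bar g=\sum E_j^2dy_j^2.\]
The metric $\bar g$ is flat, because $E_j$ depends on no coordinate other than
$y_j$. Let $Z$ and $H$ be the gradient and the Hessian of $\zeta$ for
$\bar g$, and let $\nu=1-w^2d\zeta(Z)$. At $q$ we have $\frac12\leq\nu\leq1$,
and
\[H_{ij}=\partial_i\partial_j\zeta-\delta_{ij}\frac{y_j\partial_jE_j}{\zeta E_j}.\]
For a wall coordinate, with $s=y_j/\epsilon$,
\[0\leq-\frac{y_j\partial_jE_j}{E_j}
=\frac{a_j^2\psi(s)|s\psi'(s)|}{w^2+a_j^2\psi(s)^2}\leq C\frac{a_j}w.\]
Here and below $C$ is independent of $\epsilon$. Therefore at $q$,
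\begin{equation}\label{hessian}
\tfrac12\sum dy_j^2\leq H\leq C\bigl(1+\max a_j/w\bigr)\sum dy_j^2.
\end{equation}
The metric $g$ is induced on the graph of $w\zeta$ in Minkowski space. The
Gauss equation reads
\begin{equation}\label{gauss}
\cK(V,W)=\frac{w^2}\nu\bigl(H(V,V)H(W,W)-H(V,W)^2\bigr).
\end{equation}
This proves (1).

For (2), write $g=\sum f_\alpha^2q_\alpha$, where the $f_\alpha$ are the
functions $w,a_i$ and the $q_\alpha$ are fixed semidefinite forms. By the
Schwarz inequality,
\[g(AU,W)=\sum f_\alpha\dot f_\alpha q_\alpha(U,W)
\leq\Bigl(\sum\dot f_\alpha^2q_\alpha(U,U)\Bigr)^{1/2}|W|.\]
Thus $|AU|^2\leq\sum\dot f_\alpha^2q_\alpha(U,U)$, and hence
\[J(U)\geq\sum f_\alpha\ddot f_\alpha q_\alpha(U,U)\geq|U|^2.\]

Next we compute $\cC$. We have
$\dot g=2\sum E_j\dot E_jdy_j^2-2w\dot w\,d\zeta^2$. The first term is a
Codazzi tensor for the flat metric $\bar g$. The connections of $g$ and
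$\bar g$ are related by $\nabla_VU=\bar\nabla_VU-\nu^{-1}w^2H(V,U)Z$. This
gives
\[\cC(V,W;U)=H(V,U)\beta(W)-H(W,U)\beta(V),\]
where
\[\beta=-w\dot w\,d\zeta+\frac{w^2}{2\nu}\dot g(Z,\cdot)
=\frac{w^2}\nu\sum_j\Bigl(\frac{\dot E_j}{E_j}-\frac{\dot w}w\Bigr)
\frac{y_j}\zeta\,dy_j.\]
The quotient $\dot E_j/E_j$ is a convex combination of $\dot w/w$ and
$\dot a_j/a_j$, so it is bounded independently of $\epsilon$. By
(\ref{hessian}), the norm of $\beta$ with respect to $H$ is at most
$Cw^2\epsilon$. Since $g\geq w^2g_F$, we also have
$H(U,U)\leq C\epsilon^{-3/2}w^{-2}|U|^2$. The Schwarz inequality for $H$ and
(\ref{gauss}) now yield
\[\cC(V,W;U)^2\leq w^{-2}\cK(V,W)\,H(U,U)\,|\beta|_H^2
\leq C\epsilon^{1/2}\cK(V,W)|U|^2.\]
So (\ref{admissible}) holds with $\kappa=\frac12$ for small $\epsilon$.

Finally, by the Cauchy--Binet formula the volume density of $g$ with respect
to $g_F$ equals $(\sum_IT_I^2)^{1/2}$. Here $I$ runs through the subsets of
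$\{0,\dots,k\}$, and
\[T_I=w^{d-|I|}\prod_{i\in I}a_i\,\Bigl|\bigwedge_{i\in I}\omega_i\Bigr|_{g_F}.\]
The density lies between $T_{\{0,\dots,k\}}$ and $\sum_IT_I$. The integral of
$T_I$ is comparable to $w^{d-|I|}\epsilon^{|I|}$, and hence to
$w^d\epsilon^{-|I|/2}$. So the term with $|I|=k+1$ dominates, and the formula
for the volume follows.
\end{proof}

We say that a closed manifold $M$ \emph{has a tube of codimension $k$} if it
carries a negatively curved metric for which a subset $T$ is isometric to
\[(B_7\times F,\ g_\HH+s^2\cosh^2(r)g_F).\]
Here $B_7\subset\HH^k$, $s>0$, and $(F,g_F)$ is a hyperbolic manifold of
dimension $\dim M-k$ with $k+1$ walls. We also require that
$M_0=\overline{M-T}$ is connected.

Put $D=B_1$. For a smooth positive function $V$ on $\HH^k$, let
$\nu_1(V)\leq\nu_2(V)\leq\dots$ be the minimax values of
$\int_DV|df|^2/\int_DVf^2$ on $H^1_0(D)$.

\begin{proposition}\label{weight}
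If $M$ has a tube of codimension $k$, then there is a number $c_M>0$ with the
following property. For all $V$, $N$ and $\eta\in(0,1)$ there is a metric $G$
on $M$ of curvature at most $-c_M$ such that
\begin{enumerate}
\item $G=g_\HH+g_x$ on $D\times F$, the function $\vol(F,g_x)/V(x)$ varies on
$D$ by a factor of at most $1+\eta$, and $\vol(D\times F)\leq\eta\vol(M)$;
\item $\lambda_i(M,G)\geq\min\{c_M,(1-\eta)\nu_i(V)\}$ for $1\leq i\leq N$.
\end{enumerate}
If $V$ varies in a compact subset of $C^\infty(\HH^k)$, then $G$ can be
chosen to depend continuously on $V$.
\end{proposition}
\begin{proof}
We choose parameters $\epsilon,\beta,\Lambda,\delta$, in this order.

\emph{Step 1: The metric.}
By Lemma \ref{factor}, write $V/\cosh^{d-k-1}r=a_0\cdots a_k$ on $B_3$. Let
$\chi(r)$ be a cut-off function which equals $1$ for $r\leq2$ and $0$ for
$r\geq\frac52$. Put $h=g(\epsilon^{3/2}\cosh r,\chi a)$. By Lemma \ref{graft}
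we can fix $\epsilon$ so that $h$ is a family over $B_3$ which is admissible
over $B_2$, and so that $\vol(F,h_x)/V(x)$ varies on $D$ by a factor of at
most $1+\frac\eta2$. Apply Lemma \ref{adiabatic} with the radii $1$ and $2$.
For large $\Lambda$ and then small $\delta$, the metric
\[G=g_\HH+\delta^2e^{2\Lambda\theta(r)}h_x\]
on $B_3\times F$ has curvature at most $-\frac14$. For $r\geq\frac52$ it is a
warped product with warping function $\delta w_1$, where
$w_1=\epsilon^{3/2}e^{\Lambda\theta}\cosh r$. Note that
$\Hess w_1\geq w_1g_\HH$.

Fix a smooth function $u(r)$ with $u=0$ for $r\leq3$ and $u=s\cosh r$ for
$r\geq6$, such that $u''$ is positive for $r>3$ and increasing near $3$. This
is possible because $0<\coth6<3$. Then $\Hess u\geq c\,ug_\HH$ for some
$c>0$. For $3\leq r\leq7$ put
\[G=g_\HH+W^2g_F,\qquad W=u+\delta\chi_1w_1,\]
where the cut-off function $\chi_1$ equals $1$ for $r\leq6$ and $0$ near
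$r=7$. On $M_0$ keep the given metric.

The curvatures of this warped product are convex combinations of $-1$, of
values of $-\Hess W/W$ on unit vectors, and of $-(1+|dW|^2)/W^2$ \cite{BO69}.
This bounds the curvature for $3\leq r\leq6$. For $r\geq6$, the metric $G$
converges smoothly to the given one as $\delta\to0$. So for small $\delta$,
the curvature of $G$ is bounded above by a negative number which depends only
on $M$, and $W$ is increasing. Property (1) also holds for small $\delta$.

\emph{Step 2: The region $D\times F$.}
Using the volume elements of $g_\HH+h_x$, define
\[q_\beta(f)=\int_{D\times F}\bigl(|d_xf|^2+\beta|d_Ff|^2_{h_x}\bigr)
+\beta\int_{\partial D\times F}f^2.\]
By Rellich's theorem, the eigenvalues of $q_\beta$ increase as
$\beta\to\infty$ to the Dirichlet eigenvalues of $D$ with weight
$\vol(F,h_x)$. Fix $\beta$ so that for $1\leq i\leq N$ the $i$-th one is at
least $(1-\eta)\nu_i(V)$.

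\emph{Step 3: The complement $M_1=M-(D\times F)$.}
Consider a radial geodesic from $\partial D\times F$ to $\partial M_0$. Let
$j(r)$, $1\leq r\leq7$, be the volume density of $G$ along it. On $[1,3]$ we
have $j=\delta^de^{d\Lambda\theta}j_0$, where $j_0$ is positive, continuous
and independent of $\Lambda$ and $\delta$. On $[3,7]$ the function $j$ is
increasing. So for large $\Lambda$ we have $j(r)\leq2j(r')$ whenever
$r\leq r'$. Moreover, $j(1)/j(7)$ and $j(1)\int_1^7j^{-1}$ tend to zero as
$\Lambda\to\infty$. These statements are uniform in the geodesic and in the
small number $\delta$. Along the geodesic,
\begin{equation}\label{radial}
f(r)^2\leq2f(7)^2+2\int_r^7j^{-1}\cdot\int_1^7(f')^2j.
\end{equation}

Suppose that $\int_{M_0}f=0$. As $M_0$ is connected and its metric is fixed,
$\int_{M_0}f^2$ and $\int_{\partial M_0}f^2$ are bounded by a fixed multiple
of $\int_{M_0}|\nabla f|^2$. Multiply (\ref{radial}) by $j(r)$. Integrating
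over all radial geodesics, first with $1\leq r\leq7$ and then with $r=1$, we
find that for large $\Lambda$,
\[c_M\int_{M_1}f^2\leq\frac12\int_{M_1}|\nabla f|^2\quad\text{and}\quad
\beta\int_{\partial D\times F}f^2\leq\frac12\int_{M_1}|\nabla f|^2.\]
These integrals refer to $G$, and $c_M>0$ depends only on $M$. If also
$\delta^{-2}\geq\beta$, then
\[\int_M|\nabla f|^2\geq\delta^dq_\beta(f)+c_M\int_{M_1}f^2.\]
Require in addition that $f|_{D\times F}$ is orthogonal to the first $i-1$
eigenfunctions of $q_\beta$. On the resulting subspace of codimension at most
$i$, the Rayleigh quotient is at least $\min\{c_M,(1-\eta)\nu_i(V)\}$. This
is (2).

If $V$ varies in a compact set, then the constants in Lemma \ref{factor}, the
function $\theta$ and the four parameters can be chosen uniformly. For $\beta$
this follows from Dini's theorem. The functions $a_i$, and hence $G$, then
depend continuously on $V$.
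\end{proof}

\section{Prescribing small eigenvalues}\label{prescribe}

In this section we complete the proof of Theorem \ref{thm3}. We first produce
tubes. The use of reflections for arithmetic manifolds goes back to Millson
\cite{Mi76}.

\begin{lemma}\label{tubes}
A manifold $M'$ as in Theorem \ref{thm3} has a finite cover with a tube of
codimension $1$. If $n\geq7$, it has a finite cover with a tube of
codimension $3$.
\end{lemma}
\begin{proof}
We use two facts about a separable subgroup $H$ of the fundamental group of a
closed hyperbolic manifold. First, each compact subset of the cover defined by
$H$ embeds in an intermediate finite cover \cite{Sc78}. Second, let $H$ be the
fundamental group of an embedded two-sided aspherical hypersurface. Then some
component of its preimage in a finite cover does not separate. Indeed, if the
hypersurface separates, then it bounds both sides, so $H$ is a proper subgroup
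of the groups of both sides. This remains true in a suitable finite quotient.
In the corresponding cover, every vertex of the graph dual to the preimage has
valence at least two, so this graph contains a cycle.

Let $M'$ be arithmetic of simplest type. Let $k\in\{1,3\}$ with
$d=n-k\geq k+1$. The group $\pi_1(M')$ is commensurable with the group
$\Gamma_q$ of integral isometries of $\HH^n$ for a diagonal quadratic form $q$
over a totally real field. The group $\Gamma_q$ contains the reflections
$\tau_1,\dots,\tau_n$ in the spacelike basis vectors $e_1,\dots,e_n$. Choose a
normal subgroup $\Gamma\subset\Gamma_q$ of finite index which lies in
$\pi_1(M')$ and in the congruence subgroup of level $3$. The $\tau_i$ act on
$\HH^n/\Gamma$ as commuting reflections. Let $F$ be the component through the
base point of the common fixed point set of $\tau_{d+1},\dots,\tau_n$. The
components through the base point of the fixed point sets of
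$\tau_1,\dots,\tau_{k+1}$ in $F$ are embedded, totally geodesic and mutually
orthogonal.

Suppose that $\gamma\in\Gamma$ preserves a nonempty subspace of $\HH^n$ which
$\tau_i$ fixes pointwise. The commutator of $\gamma$ and $\tau_i$ lies in
$\Gamma$ and has a fixed point, so it is trivial. Hence $\gamma e_i=\pm e_i$,
and the congruence condition gives $\gamma e_i=e_i$. It follows that our
hypersurfaces in $F$ are two-sided, so they are walls. It also follows that
$\pi_1(F)$ is the subgroup of $\Gamma$ which fixes $e_{d+1},\dots,e_n$. This
is an intersection of congruence subgroups, hence separable. The cover which
it defines is $\HH^k\times F$, with the metric $g_\HH+\cosh^2(r)g_F$. By the
first fact, $B_7\times F$ embeds in a finite cover. For $k=3$ its complement
is connected. For $k=1$ we use the second fact, noting that walls lift to
walls.

Now let $M'$ be any closed hyperbolic $3$-manifold, which we may assume to be
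orientable. Its fundamental group contains a closed quasi-Fuchsian surface
group \cite{KM12}, and this subgroup is separable \cite{A13}. By the two
facts, there are a finite cover $M$ and a nonseparating embedded orientable
quasi-Fuchsian surface $F\subset M$ whose distinct lifts to $\HH^3$ have limit
sets with disjoint convex hulls. No nontrivial element of $\pi_1(M)$ preserves
two lifts, since its axis would lie in both hulls. So the manifold $M_F$
obtained by cutting $M$ along $F$ is acylindrical. By Thurston's
hyperbolization theorem (see \cite{K01}), it has a hyperbolic metric with
totally geodesic boundary. Let $h_\pm$ be the two induced metrics on $F$.

Choose a hyperbolic metric $g_F$ on $F$ with two walls, for instance a lift of
a metric in genus two glued from four regular right-angled hexagons. Let $h_t$
be a smooth path of hyperbolic metrics with $h_t=g_F$ for $|t|\leq8$ and
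$h_t=h_\pm$ for $\pm t\geq9$. The family $\cosh^2(t)h_t$ over $[-10,10]$ is
admissible over $[-8,8]$. Lemma \ref{adiabatic}, with the radii $7$ and $8$,
yields a negatively curved metric on $[-10,10]\times F$ which has the form
required of a tube for $|t|\leq7$.

Near each end this metric is $dr^2+W(r)^2h_\pm$, where $r=|t|$, $W''>0$, and
$W,W'$ are positive and as small as we like. Let $s_0$ be less than the width
of a collar of $\partial M_F$. Extend $W$, with $W''>0$, over an interval of
length $2\coth s_0$ so that it ends with the germ of $\cosh$ at $s_0$. This is
possible because the slope of the chord is close to $\frac12\sinh s_0$. Now
attach the complement of the collar of width $s_0$ in $M_F$. We obtain a
negatively curved metric on $M$ with a tube of codimension $1$.
\end{proof}

The rest of the argument follows the method of Colin de Verdi\`ere
\cite{CdV87}: we approximate the Laplacian of a finite graph and remove the
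error with a fixed point theorem. Let $M$ have a tube of codimension
$k\in\{1,3\}$. Let $\mathcal G$ be the path with vertices $1,\dots,N$ if
$k=1$, and the complete graph on these vertices if $k=3$. Let $\cL$ be the set
of positive definite symmetric $N\times N$ matrices whose off-diagonal entries
are negative on the edges of $\mathcal G$ and zero elsewhere.

\begin{proposition}\label{graph}
For every compact set $\cL_0\subset\cL$ and every $\epsilon>0$ there are
metrics $G_L$ on $M$ of curvature at most $-1$ and symmetric matrices $S(L)$,
both depending continuously on $L\in\cL_0$, such that $\|S(L)-L\|\leq\epsilon$
and the eigenvalues of $S(L)$ are $\lambda_1(M,G_L),\dots,\lambda_N(M,G_L)$.
\end{proposition}
\begin{proof}
We may assume that $\epsilon$ is small. It suffices to achieve
$S(L)=L+O(\epsilon)$, with a constant which depends only on $\cL_0$.

\emph{Step 1: The graph.}
Add to $\mathcal G$ a vertex $0$ and the edge $\{0,1\}$. By the
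Perron--Frobenius theorem, the first column $(p_1,\dots,p_N)$ of $L^{-1}$ is
positive. Put $c_{01}=p_1$ and $c_{ij}=-L_{ij}p_ip_j$ for $i,j\geq1$. For
$\xi\in\R^N$ and $\xi_0=0$ we have
\begin{equation}\label{network}
\sum_{i,j=1}^NL_{ij}p_ip_j\xi_i\xi_j=\sum_{e=\{i,j\}}c_e(\xi_i-\xi_j)^2,
\end{equation}
where the second sum runs over the edges.

Choose open balls $W_1,\dots,W_N$ with disjoint closures in the interior of
$D$, and put $W_0=\HH^k-D$. For each edge $e=\{i,j\}$ choose a smooth function
$\sigma_e\geq0$ which is positive on a connected open set meeting $W_i$ and
$W_j$. We require that the supports are compact and pairwise disjoint, and
that the support of $\sigma_e$ misses $\overline{W_l}$ for $l\notin e$. This is
possible because a path embeds in a line and every graph embeds in a $3$-ball.

Let $H_\xi$ be the set of all $f\in H_0^1(D)$ with $f=\xi_i$ on $W_i$ for
$1\leq i\leq N$. The infimum of $\int_D\sigma_e|df|^2$ over $H_\xi$ is a
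positive multiple of $(\xi_i-\xi_j)^2$. Normalize $\sigma_e$ so that the
factor is one. Almost minimizing functions for the different edges can be
glued with a partition of unity. So the infimum of
$\int_D\sum c_e\sigma_e|df|^2$ over $H_\xi$ equals (\ref{network}).

\emph{Step 2: The weight.}
For $\eta>0$ put $\sigma=\eta+\sum c_e\sigma_e$. Let $f_i\in H^1_0(D)$ minimize
$\int_D\sigma|df|^2$ among the functions which equal $1/p_i$ on $W_i$ and
vanish on the other balls. By Step 1, the matrix
$L_\eta=(\int_D\sigma\langle df_i,df_j\rangle)$ decreases to $L$ as
$\eta\to0$. By Dini's theorem we can fix $\eta$ so that
$\|L_\eta-L\|\leq\epsilon$ on $\cL_0$.

Let $\chi_i\geq0$ be smooth, with support in $W_i$ and integral one. For $t>0$
put
\[V=\sum_{i=1}^Np_i^2\chi_i+t\sigma.\]
For the weight $V$, the functions $f_i$ have energy matrix $tL_\eta$, and their
Gram matrix tends to the identity as $t\to0$.

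Conversely, consider a sequence $t\to0$ and functions $f\in H^1_0(D)$ with
$\int_DVf^2=1$ and $\int_DV|df|^2=O(t)$. Since $\sigma\geq\eta$, they are
bounded in $H^1_0(D)$. Take $\chi_i$ to be positive on $W_i$, with support
$\overline{W_i}$. Then a weak limit of these functions belongs to $H_\xi$ for
some $\xi$ with $\sum p_i^2\xi_i^2=1$. Orthogonality passes to the limit by
Rellich's theorem, and the energy is lower semicontinuous. The same argument
applies if $L$ varies along a convergent sequence. Denote the eigenvalues of
$L$ by $\mu_1(L)\leq\dots\leq\mu_N(L)$. We conclude that for small $t$ and all
$L\in\cL_0$,
\[\nu_i(V)\geq t(\mu_i(L)-\epsilon)\quad(1\leq i\leq N),\qquad
\nu_{N+1}(V)\geq2t/\epsilon.\]
Fix such a $t$ with $t\leq c_M\epsilon$, for which the Gram matrix is also
$\epsilon$-close to the identity.

\emph{Step 3: The metric.}
Apply Proposition \ref{weight} to these weights, with $N+1$ in place of $N$
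and with error $\epsilon$. Put $G_L=tG$. Its curvature is at most
$-c_M/t\leq-1$, and
\begin{equation}\label{lower}
\lambda_i(M,G_L)\geq\mu_i(L)-O(\epsilon)\quad(1\leq i\leq N),\qquad
\lambda_{N+1}(M,G_L)\geq1/\epsilon.
\end{equation}
Pull the functions $f_i$ back to $D\times F$, extend them by zero and subtract
their mean values. After multiplication by a common constant, part (1) of
Proposition \ref{weight} shows that their Gram matrix for $G_L$ is
$1+O(\epsilon)$ and their energy matrix is $L+O(\epsilon)$. In particular
$\lambda_N<\lambda_{N+1}$. So the span $E$ of the eigenfunctions for
$\lambda_1,\dots,\lambda_N$ depends continuously on $L$.

Project the $f_i$ orthogonally to $E$. This does not increase the energy
matrix, and by (\ref{lower}) it changes the Gram matrix by $O(\epsilon)$.
Orthonormalize the projections, and let $S(L)$ be the energy matrix of the
resulting basis of $E$. Then $S(L)\leq L+O(\epsilon)$ as quadratic forms. On
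the other hand, $\tr S(L)\geq\tr L-O(\epsilon)$ by (\ref{lower}). Together
these give $S(L)=L+O(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{tubes}, let $M$ be a finite cover of $M'$ with a tube of
codimension $k$, where $k=1$ for $n\leq6$ and $k=3$ for $n\geq7$.

Let $k=1$. For $\alpha=(\alpha_1<\dots<\alpha_N)$ with $\alpha_1>0$, consider
the orthonormal polynomials for the counting measure on
$\{\alpha_1,\dots,\alpha_N\}$, with leading coefficients of alternating sign.
In this basis, multiplication by the variable is given by a tridiagonal matrix
$L(\alpha)\in\cL$. It has eigenvalues $\alpha_i$ and depends continuously on
$\alpha$. Let $\alpha$ vary in a small closed ball about
$\mu=(\mu_1,\dots,\mu_N)$. By Proposition \ref{graph}, the vector
$\lambda(\alpha)$ of the first $N$ positive eigenvalues of $G_{L(\alpha)}$ is
continuous in $\alpha$ and as close to $\alpha$ as we like. So
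$\alpha\mapsto\mu+\alpha-\lambda(\alpha)$ maps the ball to itself. By
Brouwer's theorem it has a fixed point, and there $\lambda(\alpha)=\mu$.

Let $k=3$. Then $\cL$ is open in the space of symmetric matrices. We may assume
that $N\geq2$. Let $\Pi_j$ be the orthogonal projection onto the vectors which
are supported in $\{1,\dots,j\}$ and have coordinate sum zero. These
projections are nested and their off-diagonal entries are nonpositive. Those
of $\Pi_N$ are negative. Since $\mu_2>\mu_1$, the matrix
\[L_0=\mu_1+\sum_{i=2}^N(\mu_i-\mu_{i-1})\Pi_{N+2-i}\]
lies in $\cL$, and its eigenvalues are $\mu_1,\dots,\mu_N$. Apply Proposition
\ref{graph} to a small closed ball $\cL_0$ about $L_0$, with $\epsilon$ less
than its radius. The map $L\mapsto L_0+L-S(L)$ has a fixed point
$L\in\cL_0$. Then $S(L)=L_0$, and $G_L$ is the required metric.
\end{proof}

\end{document}
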